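# The exponent of sequential calibration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the minimax calibration error over $T$ rounds of binary forecasting is $T^{\theta+o(1)}$, with the same exponent $\theta$ for adaptive and oblivious adversaries. We give a variational formula for $\theta$ with an explicit rate of convergence, so $\theta$ is computable. We also show $0.5652<\theta<0.6573$, improving the best known lower and upper exponents, $0.54389$ and $0.66294\ldots$

## 1. Introduction

In each of $T$ rounds a forecaster chooses $p_t\in[0,1]$ and an adversary simultaneously chooses $x_t\in\{0,1\}$. Both may randomize. The calibration error is
$$\sum_p|e(p)|,\qquad\text{where}\quad e(p)=\sum_{t:\,p_t=p}(x_t-p).$$
Let $\mathrm{Cal}(T)$ be its minimax expected value when both players see the past. Let $\mathrm{Cal}_{\rm obl}(T)\le \mathrm{Cal}(T)$ be the value when the adversary does not see the forecasts. The growth rate of $\mathrm{Cal}(T)$ has been open since the work of Foster and Vohra [4].

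**Previous results.**

- The classical bounds are $\Omega(T^{1/2})$ and $O(T^{2/3})$ [4, 5].
- Qiao and Valiant [6] introduced the sign-preservation game and proved $\Omega(T^{0.528})$.
- Dagan, Daskalakis, Fishelson, Golowich, Kleinberg and Okoroafor [1] proved $\Omega(T^{0.54389})$ and $O(T^{2/3-\varepsilon})$. Zhang [8] obtained an $O(T^{2/3-\varepsilon})$ bound efficiently.
- Dai and Fishelson [2] proved $O(T^{0.662942288})$.

These papers reduce calibration to sign preservation and back, but the two reductions give different exponents. They therefore leave open whether an exponent exists, and whether adaptivity changes it.

**New results.** In a finite sequence $j_1,j_2,\ldots$ of *cells* from $[n]$, call a term an *up-survivor* if all later terms are strictly larger. Call it a *down-survivor* if all later terms are strictly smaller. The last term is both. For a random sequence, let $u_t$ and $d_t$ be the conditional probabilities, given $j_1,\ldots,j_t$, that term $t$ is an up-survivor and a down-survivor respectively. Put
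$$v(n,s)=\max\ \mathbb E\sum_t\sqrt{u_td_t},$$
where the maximum is over distributions on sequences of length at most $s$. This is the maximum of an explicit continuous function on a finite-dimensional simplex. Writing $\log$ for $\log_2$, define
$$\theta_m=\max_{1\le s\le m^2}\frac{\log\big(m\,v(m,s)\big)}{\log(m^2s)},\qquad \theta=\sup_{m\ge2}\theta_m .$$

**Theorem 1.** Both $\mathrm{Cal}(T)$ and $\mathrm{Cal}_{\rm obl}(T)$ equal $T^{\theta+o(1)}$. Moreover, for every $m\ge2$,
$$\theta_m\le\theta\le\theta_m+\frac{6+\log\log m}{\log m}.\tag{1}$$

**Theorem 2.**
$$0.5652\ldots=\frac{13}{23}<\theta\le\frac{14}{25-\log 13}=0.65729\ldots$$

Theorem 1 determines the exponent to any precision by a finite computation. We do not obtain a closed form for $\theta$, and (1) converges too slowly for numerical use. As in [1, 2], our forecaster comes from the minimax theorem and is not claimed to be efficient.

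**Ideas and credit.** The starting point is the dichotomy that Spiro, Surya and Zeng [7, §3.2] use for semi-restricted Rock, Paper, Scissors. A player either deviates often from a reference strategy and pays for each deviation, or her process couples with a binomial and inherits its fluctuations. Section 3 applies this dichotomy in each cell.

Epochs, a related dichotomy, and tensor powers appear in [6], and $v$ is a fractional form of the sign-preservation games of [1, 6]. The minimax step is Hart's [5]. Removing old errors, and trading positive against negative error, come from [1]. The new ingredient that makes the two reductions match is a Davenport–Schinzel decomposition (Section 4).

## 2. Schemes and weights

A *scheme* is an adapted sequence $j_1,\ldots,j_H\in[n]\cup\{\varnothing\}$ on a finite filtered probability space. Its *steps* are the times with $j_t\ne\varnothing$. Define $u_t,d_t$ as above, now conditioning on $\mathcal F_t$. The *value* of the scheme is $\mathbb E\sum\sqrt{u_td_t}$, summed over steps.

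A *rule* assigns online a weight $\lambda_t=\lambda(j_1,\ldots,j_t)>0$ to each term of a sequence. Its *cost* on the sequence is
$$\sum_{\text{up-survivors}}\lambda_t+\sum_{\text{down-survivors}}1/\lambda_t .$$

**Lemma 3.**

(a) If a rule has cost at most $C$ on all sequences in $[n]$ of length at most $s$, then every scheme on $[n]$ with at most $s$ steps has value at most $C/2$.

(b) For every $\varepsilon>0$ there is such a rule with $C=2v(n,s)+\varepsilon$.

In particular, every such scheme has value at most $v(n,s)$.

*Proof.* The expected cost is $\mathbb E\sum(u_t\lambda_t+d_t/\lambda_t)\ge2\,\mathbb E\sum\sqrt{u_td_t}$, which gives (a).

For (b), fix $\delta\in(0,1)$ and restrict the weights to $[\sqrt{\delta/2},\sqrt{2/\delta}]$. The cost is convex in the finite vector of weights. By the minimax theorem, it suffices to respond to a known distribution on sequences. The choice $\lambda_t=\sqrt{(d_t+\delta)/(u_t+\delta)}$ has expected cost at most $2v(n,s)+2s\sqrt{3\delta}$. ∎

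We use three operations on schemes.

- *Deleting* steps by an adapted rule cannot decrease $u$ or $d$ at the remaining steps.
- *Mirroring* the cells exchanges $u$ and $d$.
- The *product* of $S$ and $S'$ replaces each step $j$ of $S$ by an independent run of $S'$, with cells $(j,j')$ ordered lexicographically. Its survival probabilities are at least $uu'$ and $dd'$. Hence $v(nn',ss')\ge v(n,s)v(n',s')$.

Survivors of one kind occupy distinct cells, so $1\le v(n,s)\le n$. Taking $s=1$ gives $\theta_m\ge1/2$. Together with the definition of $\theta_m$, these facts give, for all $s$,
$$v(m,s)\le m^{2\theta_m-1}s^{\theta_m}\le m^{2\theta-1}s^\theta.\tag{2}$$

## 3. The oblivious adversary

**Proposition 4.** Suppose a scheme on $[n]$ has at most $s$ steps, has $M$ steps in expectation, and satisfies $u_t,d_t\ge w$ at every step. Then $\mathrm{Cal}_{\rm obl}(T)\ge nwM/8000$ for all $T\ge n^2s$.

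*Proof.* Identify the cells with $n$ equal subintervals of $[0.45,0.55)$. The adversary runs the scheme. At step $t$, let $I_t$ be the chosen cell and $\mu_t$ its midpoint. The adversary plays an *epoch* of $n^2$ independent Bernoulli$(\mu_t)$ bits. For this epoch define:

- $\Delta_t$, the sum of $|p_i-\mu_t|$ over its rounds $i$ with $p_i\notin I_t$;
- $N_t$, the value of $\sum_{p\in I_t}|e(p)|$ at its end;
- $G_t$, the net change during the epoch of $\sum_{p\text{ left of }I_t}e(p)^++\sum_{p\text{ right of }I_t}e(p)^-$.

*Deviate or fluctuate.* We claim that, conditionally on $\mathcal F_t$ and all earlier rounds,
$$\mathbb E[\Delta_t+N_t]\ge n/2000.\tag{3}$$
Let $R$ count the forecasts outside $I_t$. Each contributes at least $1/(20n)$ to $\Delta_t$, so we may assume $\mathbb ER\le n^2/100$.

Let $Z=\sum(x_i-\mu_t)$ over the epoch, and let $Z'$ be the part of this sum from rounds with $p_i\notin I_t$. At the end of the epoch,
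$$\sum_{p\in I_t}e(p)=c+Z-Z'+b,$$
where $c$ is the initial value and $|b|\le n/20$. Orthogonality of martingale increments gives $\mathbb E|Z'|\le\frac12\sqrt{\mathbb ER}\le n/20$.

The centered binomial $Z$ satisfies $\mathbb EZ^4\le3(\mathbb EZ^2)^2$ for these values of $\mu_t$. Hölder's inequality then gives $\mathbb E|Z|\ge\sqrt{\mathbb EZ^2/3}\ge2n/7$. Since $|c|\le\mathbb E|c+Z|$, we get $\mathbb E|c+Z|\ge n/7$. Thus $\mathbb EN_t\ge n/7-n/10$, proving (3).

*Deviations create error.* Use $|e|=2e^+-e$ to the left of $I_t$ and $|e|=2e^-+e$ to its right. The expected change of $\sum_p|e(p)|$ during the epoch is then at most $\mathbb E[2G_t-\Delta_t+N_t]$. The total change over all epochs is nonnegative, so
$$2\,\mathbb E\sum_t(G_t+N_t)\ge\mathbb E\sum_t(\Delta_t+N_t)\ge nM/2000.\tag{4}$$

*Errors survive.* Define $Y_t(p)$ as follows. If $p\in I_t$, it is the value of $e(p)^+$ at the end of the epoch. If $p$ is left of $I_t$, it is the change of $e(p)^+$ during the epoch. Otherwise it is $0$. Telescoping from the last epoch whose cell is not to the right of $p$ gives
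$$e_{\rm final}(p)^+\ge\sum_t\mathbf 1[\text{all later cells are right of }p]\;Y_t(p).$$

Sum over $p$ and take expectations. Given $\mathcal F_t$, the future of the scheme is independent of the play through epoch $t$. So the indicator may be replaced by its conditional probability given $\mathcal F_t$, which is at least $w$ whenever $p$ is in or left of $I_t$.

This probability may in turn be replaced by $w$. For $p\in I_t$ this holds because $Y_t(p)\ge0$. For $p$ left of $I_t$, each round forecasting $p$ changes $e(p)^+$ by an amount with nonnegative conditional mean, by convexity and $\mu_t>p$.

The same argument applies to $e^-$. The expected error after the last epoch is therefore at least $w\,\mathbb E\sum(G_t+N_t)\ge nwM/4000$.

Finally, fill the remaining rounds with all ones or all zeros, according to a fair coin. The first choice preserves every positive error and the second preserves every negative error. ∎

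**Lower bound in Theorem 1.** Fix $m,s$ and a scheme of value $v=v(m,s)$. In its $K$-th power, each step carries the products $(U,D)$ of the survival probabilities of its $K$ coordinates, and $\mathbb E\sum\sqrt{UD}=v^K$.

There are only $K^{O(1)}$ possible pairs $(U,D)$. So some pair, occurring $M$ times in expectation, has $\sqrt{UD}\,M\ge v^K/K^{O(1)}$. Delete all other steps, and take the product of the resulting scheme with its mirror image.

This scheme has $m^{2K}$ cells, at most $s^{2K}$ steps, $M^2$ steps in expectation, and $u,d\ge UD$. Proposition 4 gives
$$\mathrm{Cal}_{\rm obl}(T)\ge (mv)^{2K}/K^{O(1)}\qquad\text{for }T\ge(m^2s)^{2K}.$$
Take the largest admissible $K$, then the supremum over $m,s$. This gives $\mathrm{Cal}_{\rm obl}(T)\ge T^{\theta-o(1)}$. ∎

## 4. A decomposition lemma

In the definition of $v$, returning to a cell kills the earlier visit. Calibration errors instead accumulate under repeated visits. The next lemma bridges this difference at polylogarithmic cost.

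**Lemma 5.** A sequence of at most $\tau$ cells can be partitioned online into *chunks*, and the chunks into at most $4(1+\log\tau)^2$ *tables*, so that:

1. All terms of a chunk have the same cell.
2. Each table has an integer *capacity* $\kappa\le\tau$. It contains at most $\tau/\kappa$ chunks, each with at most $\kappa$ terms, and these chunks do not interleave in time.
3. Between two chunks with the same table and the same cell, the full sequence visits both a lower and a higher cell.

*Proof.* Call a term *descending* if the most recent different term is higher or does not exist. Call it *ascending* otherwise. We treat the descending terms; the ascending terms are treated symmetrically.

Call two descending terms equivalent if they have the same cell and no lower term lies between them in the full sequence. Writing each descending term as its equivalence class gives a word $W_0$.

This word has no subsequence $abab$ with $a\ne b$. Indeed, each of the two cells would be at least the other, and the first two terms would then be equivalent. By the order-two Davenport–Schinzel bound [3], any such word on $L$ letters has at most $2L-1$ *runs*, meaning maximal stretches of equal letters.

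Given $W_c$, put the first run of each letter in group $(c,1)$ and its second run in group $(c,2)$. The remaining terms form $W_{c+1}$. All of this can be done online. If $W_c$ has $L_c\ge1$ letters, then $L_c+2L_{c+1}\le2L_c-1$, so $L_{c+1}<L_c/2$. Counting both directions, there are at most $4(1+\log\tau)$ groups.

Runs in one group do not interleave. Two of them with the same cell have different letters, so a lower term lies between them. The later run is descending, so a higher term also lies between them.

Finally, the terms numbered $2^i,\ldots,2^{i+1}-1$ in a run form a chunk, possibly incomplete. Put it in the table indexed by its group and $i$, with capacity $2^i$. At most $\tau/2^i$ runs have length at least $2^i$. ∎

Call a chunk *up-live* if no lower term follows its last term in the full sequence. Define *down-live* symmetrically. By properties 2 and 3, an up-live chunk is an up-survivor in the sequence of chunks of its table, and likewise for down-live chunks.

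Suppose the cells lie in $[m]$. By Lemma 3(b), we can give each chunk a weight $\lambda$ when it opens so that, in each table,
$$\sum_{\text{up-live}}\lambda+\sum_{\text{down-live}}1/\lambda\le V:=3v(m,\lfloor\tau/\kappa\rfloor).\tag{5}$$

**Proof of (1).** Put $L=\log m$. Consider a sequence of length at most $s\le m^4$ in $[m^2]=[m]\times[m]$, ordered lexicographically. Apply Lemma 5 to the first coordinates. This gives at most $100L^2$ tables.

Within each chunk, weight the second coordinates by a rule of cost at most $3v(m,\kappa)$. Multiply these weights by the weight of the chunk. An up-survivor of the full sequence lies in an up-live chunk and is an up-survivor within that chunk. The same holds for down-survivors. By (5), (2) and Lemma 3(a),
$$2v(m^2,s)\le900L^2\,(m^2)^{2\theta_m-1}s^{\theta_m}.$$
Hence $\theta_{m^2}\le\theta_m+(9+2\log L)/(4L)$. Iterating gives
$$\theta_M\le\theta_m+(6+\log L)/L\qquad\text{for all }M=m^{2^i}.$$

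For fixed $n\ge2$ and $s\le n^2$, put $k=\lfloor\log M/\log n\rfloor$. Then $v(M,s^k)\ge v(n,s)^k$ and $s^k\le M^2$. Therefore $\liminf_{M\to\infty}\theta_M\ge\theta_n$ for every $n$, and (1) follows. ∎

## 5. The matching forecaster

Our forecasts come from a finite set fixed in advance. By the minimax theorem, we may assume that the adversary's strategy is known. The forecaster then knows $\mu_t=\mathbb E[x_t\mid\text{past}]$. For large $T$ put
$$m=\lceil e^{\sqrt{\ln T}}\rceil,\quad h=\lceil\tfrac12\log_mT\rceil,\quad D=4(1+\log T)^2,\quad B=2\ln T+7,$$
$$Q_0=12Dm^2B^2(324D^2)^h=T^{o(1)},\qquad X_0=\sqrt{Q_0}\,T^\theta .$$

### Tasks

A *task* $(I,\tau,X,Y)$ receives at most $\tau$ values $\mu_t$ from an interval $I$ of length $\ell$. The numbers $X$ and $Y$ are its budgets for positive and negative error. The root task is $([0,1],T,X_0,X_0)$. A task is a *leaf* if
$$\ell^2\tau\le1\qquad\text{or}\qquad\ell\min(X,Y)<6Dm^2B.$$

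Any other task divides $I$ into $m$ equal cells. It splits its input into three streams according to the cell index modulo 3, and applies Lemma 5 and (5) to each stream. A chunk with cell $I'$, capacity $\kappa$ and weight $\lambda$ is passed to a new child task $(I',\kappa,X',Y')$, where
$$X'=\frac X{6D}\Big(\frac\lambda V+\frac1m\Big),\qquad Y'=\frac Y{6D}\Big(\frac1{\lambda V}+\frac1m\Big).$$
The depth of this recursion is at most $h$.

At the end of the game, call the root *up-live*. Call a child up-live if its parent is up-live and its chunk is up-live in its stream. Define down-live tasks symmetrically. A task has at most $3D$ tables, each with at most $m$ live chunks of each kind. So (5) and induction give
$$\sum_{\text{up-live leaves}}X\le X_0,\qquad\sum_{\text{down-live leaves}}Y\le X_0.\tag{6}$$

Every leaf satisfies
$$\min(X,Y)\ge B/\ell,\qquad\max(X,Y)\ge3\ell\tau+(B-3)/\ell.\tag{7}$$
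The first inequality holds at the root. It passes to children through the terms $1/m$, because their parent is not a leaf. It also implies the second inequality when $\ell^2\tau\le1$.

For the other leaves, consider $Q=\ell^2XY/(\ell^2\tau)^{2\theta}$, which equals $Q_0$ at the root. We have $X'Y'\ge XY/(6DV)^2$, and $V\le3m^{2\theta-1}(\tau/\kappa)^\theta$ by (2). So $Q$ falls by a factor of at most $324D^2$ per generation, and $Q\ge12Dm^2B^2$ throughout. Since $2\theta\ge1$, a leaf with $\ell^2\tau>1$ satisfies
$$\ell\max(X,Y)\ge\frac{Q\,\ell^2\tau}{6Dm^2B}\ge2B\ell^2\tau\ge3\ell^2\tau+B.$$
This proves (7).

### Forecasts

Each $m$-adic interval $[a,a+\ell]$ of depth at most $h$ has two *ledgers* of scale $\ell$. The left ledger is at $p=a-\ell$ and the right ledger is at $p=a+2\ell$. There are at most $4m\sqrt T$ ledgers.

To *use* a ledger means to forecast $p$, clipped to $[0,1]$, and add $x_t-p$ to its balance $e$, which starts at zero. The calibration error is at most the sum of $|e|$ over all ledgers. Clipping does not affect this, since it only shrinks increments that all have one sign.

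In round $t$ the forecaster acts as follows.

- **Clean.** If some ledger has $e>2$ and $\mu_t\le p-\ell$, or has $e<-2$ and $\mu_t\ge p+\ell$, use one such ledger.
- **Serve.** Otherwise pass $\mu_t$ from the root task down to a leaf. Use the left ledger of the leaf's interval if $X\ge Y$, and the right ledger otherwise.

### Analysis

Fix a ledger and a time $t_0$, and let $k$ be the number of its uses after $t_0$. Hoeffding's exponential supermartingale with parameter $4\ell$ shows that
$$\Big|\sum_{\text{uses after }t_0}(x_t-\mu_t)\Big|\le\frac{\ell k}2+\frac{2\ln T}\ell\tag{8}$$
fails with probability at most $2T^{-8}$. We may assume (8) for all ledgers and all $t_0$, at a cost of $o(1)$ in expected error.

Suppose a ledger ends with $e>2$. Let $t_0$ be the last round in which $e$ moves from at most $2$ to above $2$. Increments have size at most $2$, so this round is served and leaves $e\le4$. From then on $e>2$, so no later served round has $\mu_t\le p-\ell$.

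*Every leaf that uses this ledger at a time $\ge t_0$ is up-live.* Otherwise the leaf or one of its ancestors, with interval $[a',a'+\ell']\supseteq[a,a+\ell]$, is followed by a served round in a lower cell of the same stream. That round has
$$\mu_t\le a'-2\ell'\le a-2\ell\le p-\ell,$$
a contradiction.

After $t_0$, each cleaning of this ledger has $\mu_t-p\le-\ell$. Each service has $\mu_t-p\le2\ell$ for a left ledger and $\mu_t-p\le-\ell$ for a right ledger. Let $k'$ count these services. By (8),
$$e\le\frac{B-3}\ell+\begin{cases}3\ell k'&\text{for a left ledger,}\\0&\text{for a right ledger.}\end{cases}$$
By (7), this is at most the sum of $X$ over the leaves using the ledger at times $\ge t_0$. There is at least one such leaf.

Each leaf uses only one ledger. So by (6), the balances above $2$ sum to at most $X_0$. Negative balances are symmetric. Hence
$$\mathrm{Cal}(T)\le2X_0+8m\sqrt T+o(1)=T^{\theta+o(1)}.$$
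This completes the proof of Theorem 1. ∎

## 6. Proof that $\theta>13/23$

Suppose for contradiction that $\theta\le13/23$.

An *interval scheme* is a scheme whose steps are open intervals $J_t\subseteq[0,1]$. A step is an up-survivor if all later intervals lie entirely to its right, and a down-survivor if they all lie entirely to its left.

**Claim.** If all lengths $|J_t|$ and all $u_t,d_t$ are at least $2^{-L}$, where $L\ge1$, then
$$\mathbb E\sum_t|J_t|^{0.3}(u_td_t)^{1.15}=O(L^2).\tag{9}$$

*Proof.* Fix powers of two $\ell,w\le1$. Keep only the steps with $\ell\le|J_t|<2\ell$ and $w\le\sqrt{u_td_t}<2w$, and let $M$ be their expected number. There are $O(L^2)$ such classes, so it suffices to show $\ell^{0.3}w^{2.3}M=O(1)$. We may assume $M\ge1$.

Replace each interval by a grid cell of length $\ell/2$ inside it. Cut the steps into consecutive groups of $\lceil M\rceil$. There are at most two groups in expectation, and each is a scheme when conditioned on the history at its first step. By (2),
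$$wM\le2v(2/\ell,\lceil M\rceil)=O(\ell^{-3/23}M^{13/23}),$$
which rearranges to the required bound. ∎

We now construct schemes that violate (9). Put
$$\rho=\tfrac{\sqrt5-1}2,\qquad\alpha=0.1386,\qquad\beta=0.27,$$
so that $\rho+\rho^2=1$. A *block* is a nonempty interval scheme that ends by announcing an *exit* and a *margin* in $[0,1]$, subject to these conditions:

- It exits right with probability $\rho^2$. Its margin $A$ then has conditional mean $\alpha$, and its last interval lies in $[0,1-A]$.
- It exits left with probability $\rho$. Its margin $B$ then has conditional mean $\beta$, and its last interval lies in $[B,1]$.

Let $\hat u_t\le u_t$ be the conditional probability that step $t$ is an up-survivor and the exit is right. Define $\hat d_t\le d_t$ using down-survival and a left exit. Put
$$\Gamma=\mathbb E\sum_t|J_t|^{0.3}(\hat u_t\hat d_t)^{1.15}.$$

Block $\mathcal B_0$ is the single interval $(\beta,1-\alpha)$, followed by a random exit with constant margins. To run $\mathcal B_{K+1}$, first run a mirrored copy of $\mathcal B_K$ scaled to $[0,2/3]$. Margins of copies are measured before scaling.

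1. If this copy exits left, with margin $A_1$, then exit left with margin $\frac23A_1$. This has probability $\rho^2$.
2. Otherwise it exits right, with margin $B_1$. Put $W=\frac13+\frac23B_1$, and run an independent mirrored copy scaled to $[1-W,1]$.
   - If the second copy exits right with margin $B_2$, exit right with margin $WB_2$.
   - If it exits left with margin $A_2$, exit left with margin $1-W+WA_2$.

We check that this is a block. The right exit has probability $\rho\cdot\rho$. In case 2, $W$ has conditional mean $\omega=\frac13+\frac23\beta$, so the right margin has conditional mean $\omega\beta=\alpha$. The left margin has conditional mean
$$\rho\cdot\tfrac23\alpha+\rho^2(1-\omega+\omega\alpha)=0.27017\ldots>\beta.$$
Multiply the left margin by a constant less than one to make its mean exactly $\beta$.

Every interval of the second copy lies to the right of the last interval of the first copy, and hence to the right of all its up-survivors. So steps of the first copy keep their $\hat d$ and have $\hat u$ multiplied by $\rho$. The second copy is run with probability $\rho$, and its steps keep both probabilities. Therefore
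$$\Gamma(\mathcal B_{K+1})=\Big((2/3)^{0.3}\rho^{1.15}+\rho\,\mathbb E[W^{0.3}\mid\text{case 2}]\Big)\,\Gamma(\mathcal B_K).$$

Concavity gives $W^{0.3}\ge B_1+(1-B_1)3^{-0.3}$. The factor in parentheses thus exceeds
$$0.8854\cdot0.5749+0.618\,(0.27+0.73\cdot0.7192)>1.0003.$$
So $\Gamma(\mathcal B_K)$ grows exponentially in $K$. But in $\mathcal B_K$ all lengths are at least $3^{-K}/2$, and $\hat u,\hat d\ge\rho^{K+2}$. Hence (9) gives $\Gamma(\mathcal B_K)=O(K^2)$, a contradiction. ∎

## 7. Proof that $\theta\le14/(25-\log13)$

Realize a scheme in the filtration of a Brownian motion, generating the transition at time $t$ from the increment over $[t-1,t]$. This leaves $u_t,d_t$ unchanged and makes all martingales continuous.

**Lemma 6.** For every sequence $j_1,\ldots,j_H\in[2^k]\cup\{\varnothing\}$ adapted to this filtration,
$$\mathbb E\sum_t(u_td_t)^4\le(13/8)^k\,\pi,\qquad\text{where }\pi=\mathbb P(\text{there is a step}).$$

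*Proof.* For $k=0$ only the last step survives, so $\mathbb E\sum u_t=\pi$.

For $k\ge1$, split the cells into a lower half $\mathsf L$ and an upper half $\mathsf R$. For real $t\le H$ put
$$h_{\mathsf L}(t)=\mathbb P(\text{no step in }\mathsf R\text{ after time }t\mid\mathcal F_t).$$
On $[i,i+1)$ this is a continuous martingale, with limit $\mathbf 1[j_{i+1}\notin\mathsf R]\,h_{\mathsf L}(i+1)$ at $i+1$. Thus $h_{\mathsf L}$ is right-continuous and can jump only at steps in $\mathsf R$. Also $h_{\mathsf L}(H)=1$.

On the event that there is a step, let $\sigma_{\mathsf L}$ be the first time, at or after the first step, at which $h_{\mathsf L}\ge1/2$. Call a step in $\mathsf L$ *early* if it occurs strictly before $\sigma_{\mathsf L}$, and *late* otherwise. Make the symmetric definitions for $\mathsf R$.

This splits the steps into four adapted subsequences, each on $2^{k-1}$ cells. Let $u'_t\ge u_t$ and $d'_t\ge d_t$ be the survival probabilities within these subsequences.

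*Early steps.* For an early step $t$ in $\mathsf L$ to be a down-survivor, two things must happen:

1. It is a down-survivor of its subsequence, and there is no step in $\mathsf R$ during $(t,\sigma_{\mathsf L}]$.
2. There is no step in $\mathsf R$ after $\sigma_{\mathsf L}$.

The first event lies in $\mathcal F_{\sigma_{\mathsf L}}$, and on it $h_{\mathsf L}(\sigma_{\mathsf L})=1/2$ by continuity. Hence $d_t\le d'_t/2$. Symmetrically, $u_t\le u'_t/2$ for early steps in $\mathsf R$. By induction, the early steps contribute at most $2\cdot2^{-4}(13/8)^{k-1}\pi$.

*Late steps.* Let $\sigma=\min(\sigma_{\mathsf L},\sigma_{\mathsf R})$, and choose a half attaining this minimum. In a tie, choose the half containing the step at time $\sigma$, if there is one. The other half can have a late step only strictly after $\sigma$, which has conditional probability at most $1/2$.

So the probabilities that the two late subsequences are nonempty sum to at most $3\pi/2$. By induction, the late steps contribute at most $\frac32(13/8)^{k-1}\pi$.

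Since $\frac18+\frac32=\frac{13}8$, the lemma follows. ∎

Put $c=\log(13/8)$. Lemma 6 and Hölder's inequality give $v(n,s)\le2n^{c/8}s^{7/8}$. Let
$$\eta=\frac{14}{22-c}=\frac{14}{25-\log13}.$$
Take the geometric mean of this bound, with weight $8\eta/7<1$, and the bound $v(n,s)\le n$. The result is
$$v(n,s)\le2n^{2\eta-1}s^\eta.$$
Apply this to $(n^K,s^K)$, use $v(n^K,s^K)\ge v(n,s)^K$, and let $K\to\infty$. This removes the factor $2$, so $\theta\le\eta$. Theorem 2 is proved. ∎

## References

1. Y. Dagan, C. Daskalakis, M. Fishelson, N. Golowich, R. Kleinberg, P. Okoroafor. *Breaking the $T^{2/3}$ barrier for sequential calibration.* STOC 2025. arXiv:2406.13668.
2. E. Dai, M. Fishelson. *Explicit asymptotic bounds for sequential calibration beyond $T^{2/3}$.* arXiv:2610.07623, 2026.
3. H. Davenport, A. Schinzel. *A combinatorial problem connected with differential equations.* Amer. J. Math. 87 (1965), 684–694.
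4. D. Foster, R. Vohra. *Asymptotic calibration.* Biometrika 85 (1998), 379–390.
5. S. Hart. *Calibrated forecasts: the minimax proof.* In *Matching, Dynamics and Games for the Allocation of Resources*, Springer, 2025, 153–159.
6. M. Qiao, G. Valiant. *Stronger calibration lower bounds via sidestepping.* STOC 2021.
7. S. Spiro, E. Surya, J. Zeng. *Semi-restricted Rock, Paper, Scissors.* arXiv preprint, 2022.
8. Z. Zhang. *Efficient sequential calibration with $O(T^{2/3-\epsilon})$ error bound.* arXiv:2607.12928, 2026.
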